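\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newenvironment{romanenum}{\begin{enumerate}[\upshape(i)]}{\end{enumerate}}

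\begin{document}
\title{Computing newforms in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a fixed weight $k\geq 2$, we show how to compute a random newform of level $N$ and given character, with its $q$-expansions at all cusps, in time $N^{1+\eps}$. All the newforms can be computed in time $N^{2+\eps}$, and their Hecke eigenvalues at small primes in time $N^{1.626}$. These algorithms are numerical and probabilistic, their cost is polynomial in the number of digits, and their analysis is unconditional. As an exact application, we list the isogeny classes of elliptic curves over $\QQ$ of squarefree conductor $N$ in time $N^{2-c}$ for an absolute constant $c>0$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k\geq 2$. For a positive integer $N$ and a Dirichlet character $\chi$ modulo $N$ with $\chi(-1)=(-1)^k$, let $V:=S_k(\Gamma_0(N),\chi)$; its dimension is roughly $N$. Many computations with modular curves begin by finding the newforms in such spaces. For example, Zywina \cite{Zyw} obtains the action of $\SL_2(\ZZ)$ on $S_k(\Gamma(N))$, and from it models of modular curves, out of newforms and numerical values of their pseudo-eigenvalues. He identifies the growth of this computation with the level as the obstacle to going further.

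The usual way to isolate even one newform is to find an eigenvector of a matrix of size $\dim V$. The standard methods for this take at least quadratic time, also when the matrix is sparse. In this article we show that it can be done in nearly linear time, by using many Hecke operators at once. The results are stated in \S\ref{SS:results} and the method is outlined in \S\ref{SS:algorithm}. We return to $S_k(\Gamma(N))$ in \S\ref{SS:SL2} and discuss earlier work in \S\ref{SS:related}.

\subsection{Background and notation}

We write $\tau=x+iy$ and $e(z):=e^{2\pi i z}$, and $g|\gamma$ denotes the weight $k$ slash operator. Set $\mu:=[\SL_2(\ZZ):\Gamma_0(N)]$; we have $\dim V\ll\mu\ll N\log 2N$. We give $V$ the inner product
\[
\ang{g,h}=\int_{\Gamma_0(N)\backslash\mathfrak H} g\,\overline h\, y^{k-2}\,dx\,dy.
\]
Let $\calN$ be the set of newforms in $V$ of all levels dividing $N$. There is an orthogonal decomposition $V=\bigoplus_{f\in\calN}V_f$, where $V_f$ is spanned by the forms $f(d\tau)$ that lie in $V$. The dimension of $V_f$ is at most the number of divisors $d(N)$, and it equals $1$ exactly when $f$ has level $N$.

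Choose a square root of $\chi(\ell)$ for each prime $\ell\nmid N$, taking $1$ when $\chi(\ell)=1$, and extend this to a completely multiplicative function $\chi^{1/2}$. For $n$ coprime to $N$, the rescaled Hecke operator
\[
\Theta_n:=\chi^{1/2}(n)^{-1}\,n^{(1-k)/2}\,T_n
\]
is self-adjoint. It acts on $V_f$ by a real number $\lambda_f(n)$, and $|\lambda_f(n)|\leq d(n)$ by Deligne.

For $\gamma\in\SL_2(\ZZ)$ we have $f|\gamma=\sum_{n\geq0}c_n\,e((n+\kappa)\tau/w)$, where $w$ is the width of the cusp $\gamma\infty$ and $0<\kappa\leq1$. To \defi{compute $f$ to precision $B$} means to produce data from which, given $\gamma$ modulo $N$ and $M\leq 2^B$, the numbers $c_0,\dots,c_{M-1}$ can be found with error at most $2^{-B}$ in time $MB^{O(1)}$.

Time is measured in bit operations on a random access machine. Implied constants may depend on $k$ and $\eps$, except that those occurring in exponents depend only on $k$.

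\subsection{Main results}\label{SS:results}

In the first two theorems, the input consists of $N$, $\chi$ and an integer $B\geq\log_2(2N)$. The algorithms are probabilistic, and their output is as described with probability at least $1-2^{-B}$.

\begin{thm}\label{T:forms}
Fix $\eps>0$. There is a constant $A$, and a set of $O(N^{1/2+\eps})$ exceptional forms in $\calN$, for which the following hold. Each algorithm returns a list of newforms of level $N$ computed to precision $B$.
\begin{romanenum}
\item Let $f$ be a non-exceptional newform of level $N$. Given $\lambda_f(\ell)$ to within $1/100$ for the primes $\ell\leq(\log N)^A$ not dividing $N$, one can find a list containing $f$ in time $N^{1+\eps}B^{O(1)}$.
\item With no further input, one can find in time $N^{1+\eps}B^{O(1)}$ a list of at most $N^\eps$ forms that contains any given non-exceptional newform of level $N$ with probability at least $1/N$.
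\item One can list all the newforms of level $N$ in $V$ in time $N^{2+\eps}B^{O(1)}$.
\end{romanenum}
\end{thm}

When the new subspace has dimension $N^{1-o(1)}$, repeating (ii) produces a newform in expected time $N^{1+O(\eps)}B^{O(1)}$. The exponents of $N$ in the theorem cannot be lowered if each form is to be written out as far as the Sturm bound. If we ask only for the first few eigenvalues, then the entire space can be handled in less than quadratic time.

\begin{thm}\label{T:eigenvalues}
In time $N^{1.626}B^{O(1)}$, one can find a list of real vectors, indexed by the primes $\ell\leq B$ not dividing $N$, with the following property. Each vector in the list agrees with $(\lambda_f(\ell))_\ell$ to within $2^{-B}$ in every coordinate for some $f\in\calN$, and every $f\in\calN$ occurs in this way.
\end{thm}

For odd $N$, this gives for instance the whole spectrum of $T_2$. It also leads to a result with exact output.

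\begin{thm}\label{T:rational}
There is an absolute constant $c>0$ and a probabilistic algorithm that, given a squarefree integer $N$, runs in time $O(N^{2-c})$ and with probability at least $1-1/N$ lists exactly the newforms of weight $2$ on $\Gamma_0(N)$ with integer coefficients. Each form is given by its first $\mu$ coefficients.
\end{thm}

By modularity, these forms correspond to the isogeny classes of elliptic curves over $\QQ$ of conductor $N$.

\begin{remark}
Theorems~\ref{T:forms} and \ref{T:eigenvalues} do not produce coefficient fields, and Theorem~\ref{T:rational} does not produce Weierstrass equations. The powers of $B$ in our proofs are large and the constant $c$ is small. We have not implemented the algorithms.
\end{remark}

\subsection{The algorithm}\label{SS:algorithm}

We store a cusp form through truncated Fourier expansions at all the cusps. In \S\ref{S:approx}, we show that nearly linear time suffices to generate a random cusp form in this format, and to apply to it a polynomial of small degree in the $\Theta_\ell$.

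Such a polynomial in a single operator cannot separate $N$ eigenvalues lying in $[-2,2]$. We instead attach to $f$ the vector $t_f=(\lambda_f(\ell))_{\ell\leq(\log N)^A}$. The large sieve shows that $t_f$ is nearly orthogonal to all but $N^\eps$ of the other vectors (\S\ref{S:spacing}). So a polynomial of small degree can suppress all but $N^\eps$ of the newforms. The survivors are separated by a few operators $\Theta_n$ with $n$ near $N$. These are too expensive to apply to a whole form, but it is enough to evaluate the result at a few points (\S\ref{S:filters}).

To reach every newform, we cut the space containing the $t_f$ by $\log_2N$ random hyperplanes. A typical $t_f$ shares its cell with few others. The approximate projector onto a cell is a product $P'P''$, where each factor involves half of the hyperplanes and so has about $N^{1/2}$ possible values. The numbers $\ang{P'P''v,v}=\ang{P'v,P''v}$ for all the cells are thus the entries of one matrix product. This is the source of the exponent $1.626$ (\S\ref{S:verification}). In \S\ref{S:rational}, we show that a few digits of a newform decide whether its coefficients are integers.

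\subsection{Action of $\SL_2(\ZZ)$ on $S_k(\Gamma(N))$}\label{SS:SL2}

The space $S_k(\Gamma(N))$ has a basis consisting of the forms $f(d\tau/N)$, where $f$ is a newform of level $M$ with $dM\mid N^2$ whose character has conductor dividing $N$. The matrix $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ acts on $q$-expansions in the evident way. The matrix $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ acts on the basis by a monomial matrix determined by the pseudo-eigenvalues of the forms $f$, cf.~\cite[\S1.4, \S4.3 and \S4.4]{Zyw}. A pseudo-eigenvalue can be read from the leading coefficient of $f|S$. Applying Theorem~\ref{T:forms}(iii) to each level and character gives the following.

\begin{cor}
This basis of $S_k(\Gamma(N))$, and the action of $S$ on it, can be computed to precision $B$ in time $N^{5+\eps}B^{O(1)}$.
\end{cor}

Note that the dimension of the space has order $N^3$, so a dense matrix acting on it already has about $N^6$ entries.

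\subsection{Some related results}\label{SS:related}

The standard methods, based on modular symbols, Brandt matrices and the trace formula, are described in \cite{Ste,Bes}; see \cite{Ass} for general congruence subgroups. The underlying Hecke modules can be set up in nearly linear time, and Ba\"it and Page \cite{BP} have recently achieved this for Shimura curves. The expensive step is to decompose them. The closest result to Theorem~\ref{T:rational} that we know is due to Cowan \cite{Cow}, who finds the weight $2$ newforms of small degree and prime level $N$ in time $N^{2+\eps}$. There is also a Diophantine approach to elliptic curves of given conductor through Thue--Mahler equations \cite{BGR}. For a \emph{fixed} level, Mascot \cite{Mas} expands newforms in time nearly linear in the number of terms.

Imposing modularity numerically on truncated expansions is Hejhal's method \cite{Hej}; it is combined with fast Fourier transforms and iterative solvers in \cite{BMR}. Hecke operators are evaluated pointwise in \cite{Arm}. Our use of the large sieve follows Linnik's method as developed by Duke and Kowalski \cite{DK}. The separation of vectors of Hecke eigenvalues is also used, in a quantum algorithm, in \cite{KSS}. From computer science we take hashing by random hyperplanes \cite{Cha}, the search for correlations by fast matrix multiplication \cite{Val}, randomized range finding \cite{HMT}, and row sampling for least squares \cite{DMM}.

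\section{Approximating cusp forms}\label{S:approx}

We assume from now on that $N$ is large in terms of $k$ and $\eps$; the remaining levels can be treated as in \cite{Ste,Zyw}. Let $L$ be an integer exceeding a sufficiently large multiple of $\log N$, and let $\calF$ be the usual fundamental domain of $\SL_2(\ZZ)$.

\subsection{Truncated expansions}

Choose representatives $\gamma_1,\dots,\gamma_\mu$ of $\Gamma_0(N)\backslash\SL_2(\ZZ)$ and identify $g\in V$ with the vector valued function $F=(g|\gamma_i)_i$. Then
\[
\|g\|^2=\int_\calF|F|^2y^{k-2}\,dx\,dy\qquad\text{and}\qquad F|\gamma=\rho(\gamma)F,
\]
where $\rho$ is a unitary representation of $\SL_2(\ZZ)$ by monomial matrices. After tabulating $\chi$ and $\mathbb P^1(\ZZ/N\ZZ)$, a row of $\rho(\gamma)$ can be found in time $(\log N)^{O(1)}$.

Let $\Lambda$ be the Hermitian matrix with eigenvalues in $[1/N,1]$ that satisfies $e(\Lambda)=\rho(T)$. On each of its cycles, $\rho(T)$ is diagonalized by a rescaling followed by a discrete Fourier transform. So a function of $\Lambda$ can be applied to a vector in time $\mu L^{O(1)}$, working with $L^{O(1)}$ digits. We have
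\[
F(\tau)=\sum_{m\geq0}e((m+\Lambda)\tau)\,b_m\qquad\text{with } b_m\in\CC^\mu.
\]
The region $|x|\leq1$, $y\geq1/8$ meets only finitely many translates of $\calF$. The mean value inequality thus gives $|F(\tau)|\ll\|g\|$ for $y\geq1/4$, and integrating along $y=1/4$ gives
\begin{equation}\label{E:bm}
|b_m|\ll e^{\pi m/2}\|g\|.
\end{equation}
An \defi{approximation} of $g$ with \defi{error} $\eta$ is a function $\tilde F=\sum_{0\leq m<L}e((m+\Lambda)\tau)\tilde b_m$, whose coefficients have $O(L)$ digits, such that $|\tilde F-F|\leq\eta$ for $y\geq3/4$.

\begin{lemma}\label{L:operations}
Suppose that $\|g\|\leq1$ and $e^{-L}\leq\eta\leq1$.
\begin{romanenum}
\item Given an approximation with error $\eta$, and after a precomputation taking time $\mu L^{O(1)}$, one can evaluate any coordinate of $F$ at any point with $y\geq2^{-L}$ in time $L^{O(1)}$ and with error $O(\eta(1+y^{-k}))$.
\item For $M\leq 2^L$, one can then find the first $M$ Fourier coefficients of any $g|\gamma$ in time $ML^{O(1)}$ and with error $(2M)^{O(1)}\eta$.
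\item For $n<2^{L-1}$ coprime to $N$, one can evaluate any coordinate of $\Theta_ng$ at any point with $y\geq1/2$ in time $nL^{O(1)}$ and with error $(2n)^{O(1)}\eta$.
\item Given the vectors $F(j/L+i/2)$ with error $\eta$ for $0\leq j<L$, one can find an approximation of $g$ with error $O(\eta)$ in time $\mu L^{O(1)}$.
\end{romanenum}
\end{lemma}
\begin{proof}
By (\ref{E:bm}), we have $|F(\tau)|\ll e^{-2\pi y/N}$ for $y\geq1$, so $F$ is negligible for $y>NL$. Cover the rest of $\calF$ by $O(\log NL)$ discs whose doubles lie in $y\geq3/4$, and precompute $O(L)$ Taylor coefficients of $\tilde F$ at each centre. A general point is moved into $\calF$ by the Euclidean algorithm, and the automorphy factor has size at most $\max(1,y^{-k})$. This proves (i).

For (ii), evaluate $e(-\kappa\tau/w)\,g|\gamma$ at $ML$ equally spaced points of a period on the line $y=w/M$, and take a discrete Fourier transform. Since $|F|\ll1+y^{-k}$, the coefficients grow polynomially and the aliasing error is at most $(2M)^{O(1)}e^{-L}$.

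A coordinate of $T_ng$ is a linear combination of $O(n\log 2n)$ functions $g|\alpha$, with $\alpha$ an integer matrix of determinant $n$. Write each $\alpha$ as an element of $\SL_2(\ZZ)$ times an upper triangular matrix. Then (iii) follows from (i).

For (iv), the discrete Fourier transform of the periodic function $e(-\Lambda\tau)F(\tau)$ gives vectors $\tilde b_m$ with $|\tilde b_m-b_m|\ll e^{\pi m}(\eta+e^{-\pi L/2})$, by (\ref{E:bm}). For $y\geq3/4$, the $m$-th term is damped by $e^{-3\pi m/2}$, so the total error is $O(\eta)$.
\end{proof}

\begin{lemma}\label{L:sample}
One can find $L^{O(1)}$ points $\tau_j\in\calF$ and weights $w_j>0$ such that the \defi{sample vectors} $\sigma(g):=(w_j^{1/2}F(\tau_j))_j$ satisfy $|\ang{\sigma(g),\sigma(h)}-\ang{g,h}|\leq e^{-L}\|g\|\,\|h\|$ for all $g,h\in V$.
\end{lemma}
\begin{proof}
Discard the part of $\calF$ with $y>NL$, and cut the rest along the lines $y=2,4,8,\dots$. Each piece is an analytic image of a square, affine except for the lowest piece. For unit vectors $g$ and $h$, the integrand extends holomorphically to a fixed complex neighbourhood of the square, where it has size $(NL)^{O(1)}$. Gauss--Legendre quadrature with $O(L)$ nodes in each variable therefore has the required accuracy.
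\end{proof}

\subsection{Random cusp forms}

\begin{prop}\label{P:random}
There is a centred complex Gaussian vector $v\in V$, with $\mathbb E|\ang{v,g}|^2\asymp\|g\|^2$ for all $g\in V$, that can be sampled in time $\mu L^{O(1)}$. With probability at least $1-e^{-L}$, the output is an approximation of $v$ with error $e^{-L}$.
\end{prop}

We need some notation for the proof. Let $\Sigma$ be the region $|x|\leq1/2$, $y>1/2$. Let $\calH$ be the Hilbert space of holomorphic functions $F\colon\{y>1/2\}\to\CC^\mu$ with $F|T=\rho(T)F$ and
\[
\|F\|_\Sigma^2:=\int_\Sigma|F|^2y^{k-2}\,dx\,dy<\infty.
\]
It contains $V$, and $\|g\|_\Sigma\asymp\|g\|$ for $g\in V$. For $F\in\calH$, let $F^\sharp$ be the function, defined almost everywhere, that equals $F$ on $\calF$ and satisfies $F^\sharp|\gamma=\rho(\gamma)F^\sharp$ for all $\gamma\in\SL_2(\ZZ)$. Put $DF:=F-F^\sharp$. Then $\|DF\|_\Sigma\ll\|F\|_\Sigma$, and $D$ vanishes on $V$. It is essential that the constant in the next lemma does not depend on $N$.

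\begin{lemma}\label{L:gap}
For all $F\in\calH$, we have $\dist(F,V)\ll\|DF\|_\Sigma$.
\end{lemma}
\begin{proof}
Let $\psi(\tau)\geq0$ be a smooth function of $y$ that is $0$ for $y\leq0.6$ and $1$ for $y\geq0.8$. Define
\[
\varphi(\tau):=\frac{\psi(\tau)}{\sum_\gamma\psi(\gamma\tau)}\qquad\text{and}\qquad\Phi(\tau):=\sum_\gamma\varphi(\gamma\tau)\,\rho(\gamma)^{-1}(F|\gamma)(\tau),
\]
where $\gamma$ runs over $\ang{-I,T}\backslash\SL_2(\ZZ)$. The smooth function $\Phi$ transforms by $\rho$. Since $\sum_\gamma\varphi(\gamma\tau)=1$, on $\calF$ we have
\[
\Phi-F=\sum_\gamma(\varphi\circ\gamma)\,\rho(\gamma)^{-1}(DF)|\gamma\qquad\text{and}\qquad\bar\partial\Phi=\sum_\gamma\bar\partial(\varphi\circ\gamma)\,\rho(\gamma)^{-1}(DF)|\gamma.
\]
Only boundedly many $\gamma$ contribute, and only where $y\leq2$. So $\|\Phi-F\|$ and $\|y\bar\partial\Phi\|$ are $O(\|DF\|_\Sigma)$, where these two norms are taken over $\calF$.

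The quadratic form $4\|y\bar\partial\Phi\|^2$ is that of $\Delta_k-\frac k2(1-\frac k2)$, where $\Delta_k$ is the weight $k$ Laplacian for $(\Gamma_0(N),\chi)$. Its kernel is $V$, and the lowering operator carries the rest of the spectrum of $\Delta_k$ into that of $\Delta_{k-2}$, cf.~\cite[\S4]{DFI}. The resulting spectral gap is at least $k-2$ when $k\geq3$. When $k=2$, it is at least $3/16$ by Selberg's theorem \cite{Sel}. So there is a $G\in V$ with $\|\Phi-G\|\ll\|DF\|_\Sigma$. We conclude that
\[
\|F-G\|_\Sigma\leq\|DF\|_\Sigma+\|F^\sharp-G\|_\Sigma\ll\|DF\|_\Sigma+\|F-G\|\ll\|DF\|_\Sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:random}]
The functions $e((m+\Lambda)\tau)u$, with $m\geq0$ and $u$ in an orthonormal eigenbasis of $\Lambda$, are an orthogonal basis of $\calH$. Let $\Pi_L$ be the orthogonal projection onto the span $\calH_L$ of those with $m<L$. Put $\beta:=e^{-\pi L/2}$. By (\ref{E:bm}), we have $\|g-\Pi_Lg\|_\Sigma\ll\beta\|g\|$ for $g\in V$.

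Write $\calH_L=V'\oplus V''$ orthogonally, with $V':=\Pi_LV$, and let $J:=\Pi_LD^*D|_{\calH_L}$. The operator $J$ has norm $O(\beta)$ on $V'$. The space $V''$ is orthogonal to $V$, so Lemma~\ref{L:gap} gives $\ang{Jz,z}_\Sigma\asymp\|z\|_\Sigma^2$ on $V''$. For a large constant $C$ and a suitable $n=O(L)$, it follows that $(1-J/C)^n$ is within $O(L\beta)$ of the projection onto $V'$.

Let $z$ be a standard complex Gaussian vector in $\calH_L$, and let $v$ be its orthogonal projection to $V$ in $\calH$. Then $\mathbb E|\ang{v,g}_\Sigma|^2=\|\Pi_Lg\|_\Sigma^2\asymp\|g\|_\Sigma^2$. This gives the stated covariance, since the two norms on $V$ are comparable. We also have
\[
\|(1-J/C)^nz-v\|_\Sigma\ll L\beta\|z\|_\Sigma,
\]
and $\|z\|_\Sigma\leq\mu L$ with probability at least $1-e^{-L}$. By the mean value inequality, $(1-J/C)^nz$ is the desired approximation.

It remains to apply $J$ quickly. The set $\Sigma\setminus\calF$ consists of three fixed curvilinear polygons. On each of them, $DF=F-\rho(\gamma)^{-1}F|\gamma$ for a fixed $\gamma$. Quadrature as in Lemma~\ref{L:sample}, now for integrands of size $e^{O(L)}$, writes $J$ as $\tilde D^*\tilde D$ up to an error $e^{-2L}$. Here $\tilde D$ lists the weighted values of $DF$ at $L^{O(1)}$ points. It is built from monomial matrices and functions of $\Lambda$, so both it and its adjoint can be applied in time $\mu L^{O(1)}$.
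\end{proof}

\section{Spacing of Hecke eigenvalues}\label{S:spacing}

Fix constants $0<\eps<1/10$ and $0<\delta\leq1/16$, and take $A\geq3$ sufficiently large in terms of $\eps$. Set $Y:=(\log N)^A$ and let $\calP$ be the set of primes $\ell\leq Y$ not dividing $N$; we have $|\calP|\geq Y/(2\log Y)$. For $t,t'\in\RR^\calP$, put
\[
(t,t'):=\frac1{|\calP|}\sum_{\ell\in\calP}t_\ell t'_\ell\qquad\text{and}\qquad|t|:=(t,t)^{1/2}.
\]
For $f\in\calN$, the vector $t_f:=(\lambda_f(\ell))_{\ell\in\calP}$ satisfies $|t_f|\leq2$. We call $f$ \defi{exceptional} if $|t_f|^2\leq1/4$. The \defi{mass} of a subset of $\calN$ is the sum of $\dim V_f$ over its elements.

\begin{prop}\label{P:spacing}
The following hold for all sufficiently large $N$.
\begin{romanenum}
\item For any $t$ with $|t|\leq3$, the set of $f$ with $|(t_f,t)|\geq\delta$ has mass at most $N^\eps$.
\item The set of $f$ with $|t_f|^2\leq1/2$ has mass at most $N^{1/2+\eps}$.
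\item Suppose that $N$ is squarefree and $\chi$ is trivial. Then the set in {\upshape(ii)} has mass at most $N^\eps$, and at most $N^\eps$ pairs $f\neq f'$ satisfy $(t_f,t_{f'})\geq1/2$.
\end{romanenum}
\end{prop}

Small primes need not distinguish all newforms, so we will also use the following.

\begin{prop}\label{P:separation}
For all sufficiently large $N$ and any distinct $f,f'\in\calN$, there are at least $N$ integers $n\leq N^{1+\eps}$ coprime to $N$ with $|\lambda_f(n)-\lambda_{f'}(n)|\geq N^{-\eps}$.
\end{prop}

\subsection{Proof of Proposition~\ref{P:spacing}}

An orbit of $\Gamma_0(N)$ has $O(1+X/N)$ points in the region $0\leq x<1$, $y\geq1/X$, cf.~\cite[Lemma 2.10]{Iwa}. Integrating $|g|^2y^{k-2}$ over this region gives
\begin{equation}\label{E:Parseval}
\sum_{n\leq X}|a_n(g)|^2n^{1-k}\ll(1+X/N)\|g\|^2\qquad\text{for all }g\in V.
\end{equation}
The forms $f\in\calN$ are orthogonal. They satisfy $\|f\|^2\leq N^{1+o(1)}$, by the Rankin--Selberg formula and Deligne's bound. The dual of (\ref{E:Parseval}) is thus the large sieve inequality
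\[
\sum_{f\in\calN}\Big|\sum_{n\leq N,\,(n,N)=1}c_n\lambda_f(n)\Big|^2\leq N^{1+o(1)}\sum_n|c_n|^2.
\]

The numbers $\lambda_f(\ell^j)$ are obtained from $\lambda_f(\ell)$ by the orthonormal polynomials of the Sato--Tate measure on $[-2,2]$. Let $Q$ be a real polynomial on $\RR^\calP$ of total degree at most $\log N/\log Y$. Then $Q(t_f)=\sum_{n\leq N}c_n\lambda_f(n)$ with $\sum c_n^2=\mathbb E\,Q(x)^2$, where the $x_\ell$ are independent Sato--Tate variables. Therefore,
\begin{equation}\label{E:sieve}
\sum_{f\in\calN}Q(t_f)^2\leq N^{1+o(1)}\,\mathbb E\,Q(x)^2.
\end{equation}
For independent centred variables with $|Z_\ell|\leq z_\ell$, Hoeffding's inequality gives $\mathbb E(\sum Z_\ell)^{2r}\leq(Cr\sum z_\ell^2)^r$, with $C$ absolute.

For (i), take $Q(x)=(x,t)^r$ with $r=\lfloor\log N/\log Y\rfloor$; note that $r\leq Y^{1/A}$. By (\ref{E:sieve}), the number of forms in question is at most
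\[
N^{1+o(1)}\Big(\frac{36Cr}{\delta^2|\calP|}\Big)^r\leq N^{1+o(1)}\,Y^{-(1-2/A)r}\leq N^{2/A+o(1)}.
\]
For (ii), take $Q(x)=(|x|^2-1)^r$ with $r=\lfloor\log N/(2\log Y)\rfloor$. Since $\mathbb E\,x_\ell^2=1$, the same computation gives the bound $N^{1/2+1/A+o(1)}$. Both parts follow because $\dim V_f\leq N^{o(1)}$.

We now prove (iii). Under its hypotheses, no $f\in\calN$ has complex multiplication and no two are twists of each other. So $\Sym^2f$ is cuspidal on $\GL_3$ by \cite{GJ}, and for $f\neq f'$ the product $f\boxtimes f'$ is cuspidal on $\GL_4$ by \cite{Ram}. By the multiplicity one theorem of \cite{Ram}, $\Sym^2f$ determines $f$. Hence $f\boxtimes f'$, whose exterior square is $\Sym^2f\boxplus\Sym^2f'$, determines the set $\{f,f'\}$.

Each of these two families consists of $N^{O(1)}$ distinct cuspidal representations $\pi$ of conductor $N^{O(1)}$. They satisfy the Ramanujan conjecture and have a common archimedean component. For such a family, \cite[Theorem 4]{DK} states that
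\[
\sum_\pi\Big|\sum_{n\leq X}c_n\lambda_\pi(n)\Big|^2\leq X^{1+o(1)}\sum_n|c_n|^2,
\]
where $X$ is a sufficiently large fixed power of $N$. Take $r=\lfloor\log X/\log Y\rfloor$, and let $c_n$ be the indicator function of the products of $r$ distinct primes in $\calP$. The inner sum is then the $r$-th elementary symmetric function $e_r$ of the numbers $\lambda_\pi(\ell)$.

These numbers equal $\lambda_f(\ell)^2-1$ or $\lambda_f(\ell)\lambda_{f'}(\ell)$, so they lie in $[-4,4]$. For the $\pi$ that we wish to count, their sum $p_1$ satisfies $|p_1|\geq|\calP|/2$. Express $r!\,e_r$ as a signed sum, over permutations, of products of power sums. There are at most $r^{2i}$ permutations with $r-i$ cycles, and each contributes at most $32^i|p_1|^{r-i}$. As $r^2=o(|\calP|)$, we obtain $r!\,e_r=(1+o(1))p_1^r$. The number of such $\pi$ is therefore at most $X^{1+o(1)}(4r/|\calP|)^r\leq X^{2/A+o(1)}$, which proves (iii).\qed

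\subsection{Proof of Proposition~\ref{P:separation}}

We claim that $L(s,f\times\overline{f'})$ has conductor at most $N^2$ for all $f,f'\in\calN$; a general bound of this kind is in the appendix by Bushnell and Henniart to \cite{BTZ}. Suppose that $p^a$ exactly divides $N$, with $a\geq 1$. The Weil--Deligne representations $r$ and $r'$ of $f$ and $f'$ at $p$ have conductor exponents at most $a$ and have the same determinant. We must show that $r\otimes r'^\vee$ has exponent at most $2a$.

If $a=1$, then either both representations are sums of two characters that agree on inertia, or each is unramified or an unramified twist of Steinberg. In both cases the tensor product is tame with invariants of dimension at least $2$, as needed.

Now let $a\geq2$. If all the slopes of $r$ and $r'$ are at most $a/2-1$, then so are those of the tensor product, and the bound follows. Otherwise, one of the two is a sum of characters $\psi_1\oplus\psi_2$, where $\psi_1$ has exponent $b>a/2$ and $\psi_2$ has exponent at most $a-b$. Comparing determinants shows that the other has the same shape $\psi_1'\oplus\psi_2'$, with the same $b$. The character $\psi_1/\psi_1'=\psi_2'/\psi_2$ and its inverse have exponent at most $a-b$, and the other two constituents have exponent $b$. This proves the claim.

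Apart from the Euler factors at primes dividing $N$, the series $\sum_{(n,N)=1}\lambda_f(n)\lambda_{f'}(n)n^{-s}$ equals $L(s,f\times\overline{f'})/\zeta(2s)$. It has a pole at $s=1$ only when $f=f'$, and the residue is then at least $N^{-o(1)}$ by \cite{HL}. (For forms with complex multiplication this uses Siegel's theorem, which makes the threshold for $N$ ineffective.)

Set $X:=N^{1+\eps}$ and fix a non-zero smooth function $0\leq\varphi\leq1$ supported in $[1/2,1]$. Moving a contour to just right of $\operatorname{Re}s=1/2$ and applying the convexity bound \cite[Chapter 5]{IK}, we find for $f\neq f'$ that
\[
\sum_{(n,N)=1}(\lambda_f(n)-\lambda_{f'}(n))^2\varphi(n/X)\geq XN^{-o(1)}-(NX)^{1/2+o(1)}=XN^{-o(1)}.
\]
Each term is at most $4d(n)^2\leq N^{o(1)}$. So at least $XN^{-o(1)}\geq N$ terms exceed $N^{-2\eps}$.\qed

\section{Filters}\label{S:filters}

\subsection{Conventions}

Keep the notation of \S\ref{S:spacing}, with $\delta$ small in terms of $\eps$. We may assume that $B\geq Y$, since enlarging $B$ to $Y$ changes our time bounds by a factor $N^{o(1)}$. An event holds \defi{with high probability} if its probability is at least $1-2^{-10B}$; our algorithms rely on fewer than $2^{9B}$ such events. Put $\theta:=2^{-C_1B}$, where $C_1$ is a large constant depending on $k$.

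A \defi{step} is an addition of two cusp forms, a multiplication by a scalar of size $2^{B^{O(1)}}$, or an application of $\Theta_\ell$ with $\ell\leq B$. By Lemma~\ref{L:operations}(iii) and (iv), a step takes time $\mu BL^{O(1)}$ and magnifies errors by at most $2^{B^{O(1)}}$. The forms we use are linear combinations of forms obtained from random ones in $B^{O(1)}$ steps. The matrices we invert have inverses of norm $2^{B^{O(1)}}$. Taking $L$ to be a large fixed power of $B$ thus makes all rounding and quadrature errors far smaller than $\theta$, and we suppress them.

Hermitian $s\times s$ matrices are diagonalized by Jacobi's method with largest pivot. This needs $O(s^2L)$ rotations, and hence time $s^3B^{O(1)}$, for a backward error $2^{-L}$. Such an error is absorbed by the estimates below.

\subsection{Three filters}

For an operator $P$ acting by a scalar on each $V_f$, denote that scalar by $P_f$. A \defi{filter} is a polynomial $P$ in the $\Theta_\ell$, with $\ell\in\calP$, that can be applied in $B^{O(1)}$ steps and satisfies $2^{-B^{O(1)}}\leq P_f\leq1$ for all $f$. Its \defi{width} is the mass of the set of $f$ with $P_f>\theta$. We say that $f$ \defi{passes} the filter if $P_f\geq1/(8N)$.

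For an odd integer $d$, define
\[
p(x):=\sum_{j>d/2}\binom dj u^j(1-u)^{d-j},\qquad\text{where } u=\frac12+\frac{x}{4B^2}.
\]
On $[-B^2,B^2]$ we have $4^{-d}\leq p\leq1$, and $p(x)\geq1/2$ for $x\geq0$. By Hoeffding's inequality, we can take $d=O(B^5)$ so that $p(x)\leq\theta$ for $-B^2\leq x\leq-\delta$.

Let $E:=|\calP|^{-1}\sum_{\ell\in\calP}\Theta_\ell^2$, so that $E_f=|t_f|^2$. Proposition~\ref{P:spacing} gives us two filters at once.
\begin{itemize}
\item The filter $P^{\mathrm{exc}}:=p(1/4-E)$ has width at most $N^{1/2+\eps}$. Every exceptional form passes it.
\item For $|t|\leq3$, the filter $P^t:=p(|\calP|^{-1}\sum_\ell t_\ell\Theta_\ell-1/8)$ has width at most $N^\eps$. Every non-exceptional $f$ with $|t_f-t|\leq1/100$ passes it.
\end{itemize}

For the third, let $m$ be the even integer with $N\leq2^m<4N$. Choose independent standard real Gaussians $z_{j,\ell}$ and put $X_j:=|\calP|^{-1/2}\sum_{\ell\in\calP}z_{j,\ell}\Theta_\ell$ for $1\leq j\leq m$. With high probability, all the $X_j$ have norm at most $B^2$. For $\xi\in\{\pm1\}^m$, define the filter
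\[
P^\xi:=p(E-1/8)\prod_{j=1}^mp(\xi_jX_j).
\]

\begin{lemma}\label{L:hash}
Let $f$ be non-exceptional and let $\xi_j$ be the sign of $(X_j)_f$. With probability at least $1/2$, the form $f$ passes $P^\xi$ and this filter has width at most $5N^\eps$.
\end{lemma}
\begin{proof}
When the $X_j$ have norm at most $B^2$, we have $P^\xi_f\geq2^{-m-1}\geq1/(8N)$. Moreover, $P^\xi_{f'}>\theta$ then implies that
\begin{equation}\label{E:visible}
|t_{f'}|\geq1/4\qquad\text{and}\qquad\xi_j(X_j)_{f'}>-\delta\quad\text{for all }j.
\end{equation}
The forms $f'$ with $|(t_f,t_{f'})|\geq\delta$ have mass at most $N^\eps$. Take any other $f'$ with $|t_{f'}|\geq1/4$. The variables $a=(X_j)_f$ and $a'=(X_j)_{f'}$ are jointly Gaussian, with standard deviations $|t_f|$ and $|t_{f'}|$ and with correlation at most $8\delta$. The condition in (\ref{E:visible}) for a given $j$ thus has probability at most
\[
\Pr(aa'>0)+\Pr(|a'|<\delta)\leq\tfrac12+\tfrac1\pi\arcsin(8\delta)+4\delta\leq\tfrac12+8\delta.
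\]
These conditions are independent as $j$ varies. So the expected mass of the forms satisfying (\ref{E:visible}) is at most $N^\eps+2^{-m}(1+16\delta)^m\dim V\leq2N^\eps$. The lemma follows from Markov's inequality.
\end{proof}

\subsection{Compression}\label{SS:compression}

Fix a filter $P$ and an integer $s\geq1$; if $s>\dim V$, we replace it by $\dim V$. Let $v_1,\dots,v_s$ be independent random forms as in Proposition~\ref{P:random}. Let $W$ be the span of $Pv_1,\dots,Pv_s$, and let $\Pi$ be the orthogonal projection onto $W$.

Fix also positive integers $n_0=1,n_1,\dots,n_u$ coprime to $N$, with $u$ and all the $n_j$ at most $4^B$. Choose $\alpha_0,\dots,\alpha_u$ independently and uniformly in $[0,1]$, and define the self-adjoint operator
\[
Z:=P\sum_{j=0}^u\alpha_j\Theta_{n_j}.
\]

\begin{lemma}\label{L:compression}
There is a number $K=2^{O(B)}$, not depending on $C_1$, such that the following hold with high probability.
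\begin{romanenum}
\item The Gram matrix of $Pv_1,\dots,Pv_s$ has an inverse of norm $2^{B^{O(1)}}$.
\item If $P$ has width at most $s$, then $\|(1-\Pi)Z\|\leq K\theta$ and hence $\|Z-\Pi Z\Pi\|\leq2K\theta$.
\item If $f$ passes $P$, then $|Z_f|\geq1/K$, and $|\lambda_f(n_j)-\lambda_{f'}(n_j)|\leq K|Z_f-Z_{f'}|$ for all $f'\in\calN$ and all $j$.
\end{romanenum}
\end{lemma}
\begin{proof}
Let $V_1$ be spanned by $s$ orthonormal eigenvectors of $P$ with the largest eigenvalues. Let $\Omega\colon\CC^s\to V$ have columns $v_a$, and let $\Omega_1$ be its projection to $V_1$. Given all but one column of $\Omega_1$, the component of the remaining column along a unit vector of $V_1$ orthogonal to them is Gaussian with variance $\gg1$. So $\|\Omega_1^{-1}\|$ and $\|\Omega\|$ are $2^{O(B)}$ with high probability. Together with the lower bound on the eigenvalues of a filter, this proves (i).

For a unit vector $h\in V$, choose $z\in\CC^s$ so that $h-\Omega z$ is orthogonal to $V_1$. Then $\|h-\Omega z\|\leq2^{O(B)}$. If $P$ has width at most $s$, then $Ph$ is within $2^{O(B)}\theta$ of $P\Omega z\in W$. This proves (ii).

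For a non-zero real vector $r=(r_j)$, the probability that $|\sum\alpha_jr_j|\leq\beta\max|r_j|$ is at most $2\beta$. Apply this, with $\beta=2^{-20B}$, to the $O(\mu^2)$ vectors given by
\[
r_j=P_f\lambda_f(n_j)\qquad\text{and by}\qquad r_j=P_f\lambda_f(n_j)-P_{f'}\lambda_{f'}(n_j).
\]
Those of the first kind have $r_0=P_f$. Those of the second kind satisfy $P_f(\lambda_f(n_j)-\lambda_{f'}(n_j))=r_j-r_0\lambda_{f'}(n_j)$. Part (iii) follows since $P_f\geq1/(8N)$.
\end{proof}

\subsection{Finding eigenvalues}

\begin{prop}\label{P:readoff}
Suppose that we are given the numbers $\ang{\Theta_\ell^iP^jv_a,v_b}$ for $0\leq i\leq2$, $j\in\{2,3\}$, $1\leq a,b\leq s$ and all primes $\ell\leq B$ not dividing $N$. In time $s^3B^{O(1)}$, one can find a list of at most $s$ vectors that has the following properties with high probability. Each vector is within $2^{-B}$ of $(\lambda_f(\ell))_\ell$ for some $f\in\calN$. If $P$ has width at most $s$, then every $f$ that passes $P$ occurs.
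\end{prop}
\begin{proof}
Take $n_1,\dots,n_u$ to be the primes in question. The given numbers determine the inner product on $W$ and the compressions to $W$ of $Z$, $\Theta_\ell$ and $\Theta_\ell^2$. Compute an orthonormal basis of $W$ consisting of eigenvectors of $\Pi Z\Pi$. For each vector $h=\sum_fh_f$ of this basis, with $h_f\in V_f$, compute $t_\ell:=\ang{\Theta_\ell h,h}$ and
\[
R:=\sum_\ell\big(\ang{\Theta_\ell^2h,h}-t_\ell^2\big)=\sum_f\|h_f\|^2\sum_\ell(\lambda_f(\ell)-t_\ell)^2.
\]
Put $(t_\ell)$ in the list if $R\leq4^{-B-1}$. The second expression for $R$ shows that every listed vector is as claimed.

Now suppose that $P$ has width at most $s$ and that $f$ passes. By Lemma~\ref{L:compression}(ii), $\Pi Z\Pi$ has an eigenvalue within $2K\theta$ of $Z_f$. It is non-zero since $|Z_f|\geq1/K$, so it belongs to one of our vectors $h$. We have $\|(Z-Z_f)h\|\leq4K\theta$. Lemma~\ref{L:compression}(iii) then gives $\|(\Theta_\ell-\lambda_f(\ell))h\|\leq4K^2\theta$ for each $\ell$. For $C_1$ large, the vector attached to $h$ is therefore listed and is within $2^{-B}$ of $(\lambda_f(\ell))_\ell$.
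\end{proof}

\subsection{Finding newforms}

\begin{prop}\label{P:extract}
Given a filter $P$ of width at most $s$, one can find in time $s^2N^{1+2\eps}B^{O(1)}$ a list of at most $s$ newforms of level $N$, computed to precision $B$, that includes all those passing $P$. The probability of failure is $O(2^{-10B})$.
\end{prop}
\begin{proof}
Set $u:=\lceil B^2N^\eps\rceil$, and choose $n_1,\dots,n_u$ independently and uniformly among the integers up to $N^{1+\eps}$ coprime to $N$. By Proposition~\ref{P:separation}, with high probability
\begin{equation}\label{E:separated}
\max_j|\lambda_f(n_j)-\lambda_{f'}(n_j)|\geq N^{-\eps}\qquad\text{for all distinct }f,f'\in\calN.
\end{equation}
Put $\omega:=1/(KN)$. If $f$ has level $N$ and passes $P$, then Lemma~\ref{L:compression}(iii) shows that $Z_f$ is a simple eigenvalue of $Z$ at distance at least $\omega$ from $0$ and from the other eigenvalues.

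We next approximate $\Pi Z\Pi$. Compute an orthonormal basis $h_1,\dots,h_s$ of $W$ and the forms $Ph_a$; this takes time $s^2\mu B^{O(1)}$. Let $Q$ be the matrix with columns $\sigma(h_a)$. By Lemma~\ref{L:sample}, we may treat these columns as orthonormal. Choose $r:=sB^2$ rows of $Q$ independently, taking the row $Q_i$ with probability $\pi_i:=|Q_i|^2/s$. Let $U$ be the matrix that selects these rows and scales row $i$ by $(r\pi_i)^{-1/2}$.

The matrix $Q^*U^*UQ$ has expectation $I$ and is a sum of $r$ independent positive semidefinite matrices of norm $B^{-2}$. By the matrix Chernoff inequality \cite[Theorem 1.1]{Tro}, its eigenvalues are all at least $1/2$ except with probability at most $se^{-B^2/8}$. We also have $\mathbb E|Uz|^2\leq|z|^2$ for each fixed vector $z$.

Each of the $r$ entries of $U\sigma(Zh_a)$ is a multiple of a single value of one coordinate of $\sum_j\alpha_j\Theta_{n_j}(Ph_a)$. By Lemma~\ref{L:operations}(iii), we can compute all these entries, for all $a$, in time
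\[
s\cdot r\cdot u\cdot N^{1+\eps}B^{O(1)}=s^2N^{1+2\eps}B^{O(1)}.
\]
Solve the least squares problem $UQz\approx U\sigma(Zh_a)$. The solution differs from the coordinate vector of $\Pi Zh_a$ by at most $\sqrt2\,|U\sigma((1-\Pi)Zh_a)|$. By Lemma~\ref{L:compression}(ii) and Markov's inequality, with high probability this is at most $2^{O(B)}\theta$ for all $a$. After taking the Hermitian part, we have a self-adjoint operator $\tilde Z$ on $W$. Extended by zero to $V$, it satisfies $\|\tilde Z-Z\|\leq\theta^{1/2}$.

Diagonalize $\tilde Z$. Keep the unit eigenvectors whose eigenvalue is simple and at distance at least $\omega/2$ from $0$ and from the other eigenvalues. By the perturbation theory of Hermitian matrices, each is within $O(\theta^{1/2}/\omega)$ of a unit eigenvector of $Z$ with a simple eigenvalue. Every passing newform of level $N$ is obtained in this way, up to a scalar. Since the eigenspaces of $Z$ are sums of spaces $V_f$, an eigenvector with a simple eigenvalue is a multiple of a newform $f$ of level $N$.

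The first coefficient of this unit vector has absolute value $\|f\|^{-1}\geq1/N$, and we divide by it. For $C_1$ large, Lemma~\ref{L:operations}(ii) shows that we have computed $f$ to precision $B$.
\end{proof}

\section{Verification of the algorithms}\label{S:verification}

\subsection{Proof of Theorem~\ref{T:eigenvalues}}

By \cite{LU}, an $n\times n^2$ matrix and an $n^2\times n$ matrix can be multiplied with $O(n^{3.2517})$ arithmetic operations. We apply this exactly, to sample vectors that have been scaled to have entries in $\ZZ[i]$ with $B^{O(1)}$ digits. Splitting into blocks, we find that all the inner products between two families of $N^{1/2+\eps}B^{O(1)}$ cusp forms can be computed in time
\begin{equation}\label{E:product}
N^{1.62585+O(\eps)}B^{O(1)}.
\end{equation}

First take $P=P^{\mathrm{exc}}$ and $s=\lceil N^{1/2+\eps}\rceil$. The forms $\Theta_\ell^iP^jv_a$ can be computed in time $s\mu B^{O(1)}$, and their inner products with the $v_b$ in time (\ref{E:product}). Proposition~\ref{P:readoff} then accounts for all the exceptional forms, in a further time $N^{3/2+3\eps}B^{O(1)}$.

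Now take $s=\lceil5N^\eps\rceil$, and use the same forms $v_1,\dots,v_s$ for all the filters $P^\xi$. Write $P^\xi=P'P''$, where $P'$ depends only on the first $m/2$ signs and $P''$ only on the last $m/2$. These operators commute and are self-adjoint, so
\[
\ang{\Theta_\ell^i(P^\xi)^jv_a,\,v_b}=\ang{\Theta_\ell^i(P')^jv_a,\,(P'')^jv_b}.
\]
As $\xi$ varies, only $N^{1/2+\eps}B^{O(1)}$ forms occur on the right hand side. We compute them in time $N^{3/2+\eps}B^{O(1)}$ and their inner products in time (\ref{E:product}). We then apply Proposition~\ref{P:readoff} to each of the $2^m<4N$ filters, which takes time $N^{1+3\eps}B^{O(1)}$ in total.

By Lemma~\ref{L:hash}, a given non-exceptional form passes one of these filters having width at most $s$ with probability at least $1/2$. After $B^2$ independent repetitions, with high probability every form has been found. The theorem follows on taking $\eps$ small enough that the exponent of $N$ in (\ref{E:product}) is less than $1.626$.\qed

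\subsection{Proof of Theorem~\ref{T:forms}}

It suffices to obtain the stated bounds with $O(\eps)$ in place of $\eps$. The number of exceptional forms is bounded by Proposition~\ref{P:spacing}(ii).

For (i), the input is a vector $t$ with $|t-t_f|\leq1/100$. Apply Proposition~\ref{P:extract} to the filter $P^t$.

For (ii), choose the operators $X_j$, and then choose $\xi$ uniformly at random. Apply Proposition~\ref{P:readoff} to the single filter $P^\xi$ with $s=\lceil5N^\eps\rceil$, computing the inner products directly. Then apply Proposition~\ref{P:extract} to $P^t$ for each vector $t$ that is returned. By Lemma~\ref{L:hash}, a given non-exceptional newform of level $N$ is found with probability at least $2^{-m}/3>1/(12N)$. It is enough to repeat this $24$ times.

For (iii), run the algorithm in the proof of Theorem~\ref{T:eigenvalues} with the present $\eps$. It returns $N^{1+\eps}B^{O(1)}$ vectors $t$, and we apply Proposition~\ref{P:extract} to each $P^t$. We also apply it to $P^{\mathrm{exc}}$, which takes time $N^{2+4\eps}B^{O(1)}$. This finds every newform of level $N$. To remove repetitions, choose integers $n_j$ as in (\ref{E:separated}) and compare the corresponding coefficients of each pair of forms found. The total time is $N^{2+O(\eps)}B^{O(1)}$.\qed

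\section{Rational newforms}\label{S:rational}

In this section, $k=2$, the character is trivial, and $N$ is squarefree and large.

\subsection{Recognizing integers}

A coefficient of a newform may have degree about $N$ over $\QQ$. So Liouville's inequality calls for about $N$ digits to decide whether it is an integer. Far fewer digits are needed when the coefficients are considered together.

\begin{prop}\label{P:rounding}
Put $r:=\lceil\log N\rceil$ and $\eta:=\exp(-(\log N)^3)$. Let $f$ be a newform of level $N$, and suppose that there are integers $c_n$ with $|a_n(f)-c_n|\leq\eta$ for all $1\leq n\leq rN$. Then all the coefficients of $f$ are integers.
\end{prop}
\begin{proof}
For $Q\mid N$, let $w_Q$ be the Atkin--Lehner involution and write $f|w_Q=\nu_Qf$ with $\nu_Q=\pm1$. The cusps of $X_0(N)$ are the points $w_Q(\infty)$, and $w_Q(\infty)$ has width $Q$. We claim that there is a $g\in V$ such that
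\begin{equation}\label{E:jets}
g|w_Q=\nu_Q\sum_{n=1}^{rQ}c_nq^n+O(q^{rQ+1})\qquad\text{for all }Q\mid N.
\end{equation}
By Serre duality, such a $g$ exists if and only if
\begin{equation}\label{E:residue}
\sum_{Q\mid N}\nu_Q\sum_{n=1}^{rQ}c_n\,a_{-n}(H\circ w_Q)=0
\end{equation}
for every function $H$ on $X_0(N)$ whose poles are bounded by the divisor $r\sum_QQ\cdot w_Q(\infty)$. These functions are the quotients $h/\Delta^r$ with $h\in M_{12r}(\Gamma_0(N))$.

By Sturm's bound \cite[Theorem 9.18]{Ste}, the space $M_{12r}(\Gamma_0(N))$ is spanned by the following forms:
\begin{itemize}
\item the Eisenstein series $E_{12r}(d\tau)$ with $d\mid N$, scaled to have coprime integer coefficients;
\item the sums $\sum_\phi a_j(\phi)\phi(d\tau)$ with $j\leq r\mu$ and $dM\mid N$, where $\phi$ runs over the newforms of weight $12r$ and level $M$ with prescribed Atkin--Lehner signs.
\end{itemize}
These forms have integer coefficients, and those of index at most $rN$ have size $N^{O(r)}$. Each $w_Q$ takes one of these forms to a multiple of another, by a rational number whose numerator and denominator divide $N^{12r}$. We also have $\Delta|w_Q=Q^6\Delta(Q\tau)$.

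So for $h$ in this spanning set, the left hand side of (\ref{E:residue}) is a linear form in the $c_n$ whose coefficients have size $N^{O(r)}$ and have a common denominator $N^{O(r)}$. It vanishes when each $c_n$ is replaced by $a_n(f)$. Since $\eta N^{O(r)}<1$, it vanishes at the integers $c_n$ as well. This proves the claim.

Now apply (\ref{E:bm}) to the form $g-f$. By (\ref{E:jets}), its vectors $b_0,\dots,b_{r-1}$ have size at most $\eta N^{O(1)}$. Therefore,
\[
\|g-f\|\ll\eta N^{O(1)}+e^{-\pi r/2}\|g-f\|,
\]
and hence $\|g-f\|\leq\eta N^{O(1)}$. The form $g':=\nu_N\,g|w_N$ is equally close to $f$. Its first $rN\geq\mu/6$ coefficients are integers, so all of them are integers by Sturm's bound.

By (\ref{E:Parseval}), we have $|a_n(g')-a_n(f)|\leq\eta N^{O(1)}$ for $n\leq\mu^2$. For $j,n\leq\mu$, the integer $a_n(T_jg')-a_j(g')a_n(g')$ thus has size at most $\eta N^{O(1)}$, and so it is zero. It follows that $g'$ is an eigenvector of $T_1,\dots,T_\mu$, and these operators span the Hecke algebra. So $g'$ lies in one of the spaces $V_{f'}$. It is not orthogonal to $f$, because $\|f\|\gg1$ by (\ref{E:Parseval}). Since $a_1(g')=1$, we conclude that $g'=f$.
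\end{proof}

\subsection{Proof of Theorem~\ref{T:rational}}

Choose an absolute constant $0<\beta\leq1/2$ so that the algorithm of Theorem~\ref{T:eigenvalues}, with $B=\lceil N^\beta\rceil$, runs in time $O(N^{1.9})$. Take $\eps$ small in terms of $\beta$, and let $\calP$ be as in \S\ref{S:spacing}.

Run that algorithm. Let $\mathcal C$ be the set of integer vectors $(c_\ell)_{\ell\in\calP}$ for which some vector $t$ in the output satisfies $|t_\ell-c_\ell/\sqrt\ell|\leq2^{-B}$ for all $\ell\in\calP$. The set $\mathcal C$ contains $(a_\ell(f))_{\ell\in\calP}$ for each newform $f$ with integer coefficients. Conversely, for each element of $\mathcal C$ there is an $f\in\calN$ with $|a_\ell(f)-c_\ell|\leq2^{-B/2}$ for all $\ell\in\calP$, and different elements have different $f$. We bound $|\mathcal C|$ by counting these forms.\medskip

\noindent$\bullet$ \textbf{Case 1}: \emph{We have $a_\ell(f)\neq c_\ell$ for some $\ell\in\calP$.}

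There are $O(Y^{3/2})$ possible pairs $(\ell,c_\ell)$. For each pair, the non-zero eigenvalues of $T_\ell-c_\ell$ on $V$ have absolute value at most $5\sqrt Y$, and their product is a non-zero integer. So $O(\mu(\log Y)/B)$ of them have absolute value at most $2^{-B/2}$. This case contributes $O(N^{1-\beta+\eps})$ forms.\medskip

\noindent$\bullet$ \textbf{Case 2}: \emph{We have $a_\ell(f)=c_\ell$ for all $\ell\in\calP$, but $f$ has an irrational coefficient.}

Some Galois conjugate $f'\neq f$ in $\calN$ has $t_{f'}=t_f$. Thus $|t_f|^2\leq1/2$ or $(t_f,t_{f'})\geq1/2$. By Proposition~\ref{P:spacing}(iii), this case contributes $O(N^\eps)$ forms.\medskip

\noindent$\bullet$ \textbf{Case 3}: \emph{All the coefficients of $f$ are integers.}

The form $f$ comes from an elliptic curve over $\QQ$ of conductor dividing $N$. There are $O(N^{1/2+\eps})$ such curves by Brumer and Silverman \cite{BS}.\medskip

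We deduce that $|\mathcal C|\ll N^{1-\beta+\eps}$. For the rest of the algorithm, lower the precision to $B=\lceil Y+(\log N)^4\rceil$. Apply Proposition~\ref{P:extract} to the filter $P^t$ with $t=(c_\ell/\sqrt\ell)_\ell$ for each element of $\mathcal C$. Apply it also to $P^{\mathrm{exc}}$, which has width at most $N^\eps$ by Proposition~\ref{P:spacing}(iii). Each application takes time $N^{1+O(\eps)}$, and every newform of level $N$ with integer coefficients is among the forms found.

For each form found, compute the first $N\lceil\log N\rceil$ coefficients. Keep the form if the computed values are all within $\eta/2$ of integers, with $\eta$ as in Proposition~\ref{P:rounding}. By that proposition, we keep exactly the forms with integer coefficients. Round their first $\mu$ coefficients and remove repetitions by sorting. The total time is $O(N^{1.9}+N^{2-\beta+O(\eps)})$, and the probability of failure is less than $1/N$.\qed

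\end{document}
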